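\documentclass{amsart}

\usepackage{amsmath, amssymb, amsthm}
\theoremstyle{plain}
  \newtheorem{thm}{Theorem}
  \newtheorem{prop}{Proposition}
\theoremstyle{definition}
  \newtheorem*{rem}{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Got}{\mathcal{G}}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\Map}{Map}

\begin{document}

\title{Free loop spaces and the rank conjecture for products of spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The rank conjecture says that if $(\Z/p)^r$ acts freely on a product of $m$ spheres, then
$r\leq m$. It is open for odd $p$. We do not settle it in full. We prove two results towards it,
both valid at every prime, using a Smith inequality for free loop spaces in which cohomological
degrees are bounded from above.

First, the conjecture holds for spheres of arbitrary dimensions if the group elements are
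equivariantly homotopic to the identity. In the simply connected case, a condition on mod $p$
homology suffices. More generally, the $p$-rank of the torsion in the Gottlieb group of a finite
complex is at most the degree of growth of the mod $p$ loop space homology of its universal cover.

Second, for every free action on a product of spheres of dimensions $n_i\geq 2$ we have
$r\leq m(1+\kappa\log_p(80m))$, where $\kappa$ is the mean of the $n_i$ divided by $\min n_i-1$.
For spheres of comparable dimensions, this gives $r=O(m\log m)$ uniformly in $p$, and
$r\leq(1+o(1))m$ when $\log p/\log(2m)\to\infty$.
\end{abstract}
\maketitle

\section{Introduction}

Let $p$ be a prime, and let $G=(\Z/p)^r$ act freely on a finite complex $X$ homotopy equivalent to
$S^{n_1}\times\dots\times S^{n_m}$. The rank conjecture, which goes back to Conner \cite{Conner},
predicts that $r\leq m$.

The conjecture is known for $m\leq 2$ \cite{Heller}. For spheres of equal dimensions, it was proved
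by Carlsson \cite{Carlsson} for homologically trivial actions and by Adem and Browder \cite{AB} for
all actions at odd primes. Hanke \cite{Hanke} proved it for $p>3\dim X$. Okutan and Yal\c{c}{\i}n
\cite{OY} proved it when the dimensions are large in terms of $m$ and of the differences $n_i-n_j$.
Recently, VandeBogert \cite{V} settled the case $p=2$. The same paper announces a joint result with
Walker for all primes, which for products of spheres gives
\begin{equation}\label{eq:VW}
 r\leq m\,(p-1)\log_p 2 .
\end{equation}
The factor in \eqref{eq:VW} grows almost linearly with $p$. Thus, for spheres of different
dimensions, there is a wide range of primes where neither \eqref{eq:VW} nor Hanke's theorem gives a
bound close to $m$.

Our tool is an inequality for the free loop space $LY$ of a finite complex $Y$ of dimension $N$.
Write $b_j(W)=\sum_{i\leq j}\dim H^i(W;\F_p)$, and let $L_cY$ be the component of $LY$ labeled by a
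conjugacy class $c$ of $\pi_1(Y)$. We show that
$$
\sum_{c'^p=c} b_j(L_{c'}Y)\leq b_{p(j+N)+1}(L_cY)
$$
(see Theorem \ref{thm:smith}). For $Y=X/G$ with $X$ simply connected and $c=1$, there are $p^r$ terms
on the left. On the other hand, $b_j(L_1Y)$ grows at most like $j^m$, and this function is multiplied
by $p^m$ when $j$ is multiplied by $p$. To conclude that $r\leq m$, one has to compare the different
components of $LY$.

The components labeled by elements of the Gottlieb group $\Got(Y)\subset\pi_1(Y)$ are all weakly
equivalent. This bounds the $p$-rank of the torsion of $\Got(Y)$ by the degree of growth of loop
space homology (see Theorem \ref{thm:gottlieb}), a mod $p$ analogue of the inequality of Allday and
Halperin \cite{AH} for almost free torus actions. As a consequence, the rank conjecture holds for all
primes and all dimensions if the elements of $G$ are equivariantly homotopic to the identity (see
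Theorem \ref{thm:central}). For $X$ simply connected, it is enough that the mod $p$ fundamental class
of $X/G$ lifts to each component of its free loop space (see Theorem \ref{thm:homological}).

For an arbitrary free action, we compare the components up to an explicit factor. Assume that
$n=\min n_i\geq2$, and put
$$
\kappa=\frac{n_1+\dots+n_m}{m\,(n-1)} .
$$
We prove that an abelian $p$-group of exponent $q$ acting freely on $X$ has order at most
$(80m)^{\kappa m}q^m$ (see Theorem \ref{thm:general}). In particular,
\begin{equation}\label{eq:main}
 r\leq m\bigl(1+\kappa\log_p(80m)\bigr).
\end{equation}
Nothing is assumed about the action on homology. If $n_i\leq Kn$ for all $i$, then $\kappa\leq 2K$,
so the bound does not depend on the size of the spheres. It improves on \eqref{eq:VW} as soon as
$p-1-\log_2p>\kappa\log_2(80m)$, and it gives $r\leq(1+\epsilon)m$ for
$p\geq(80m)^{\kappa/\epsilon}$. The full conjecture for odd $p$ remains open.

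The idea of comparing a factor $p^r$ produced by Smith theory with an a priori upper bound is that of
\cite{V}, where the cyclic group permutes the factors of a tensor power. Smith inequalities for
iterated loops are known in Floer theory \cite{SZ}, and their algebraic counterpart is Kaledin's
noncommutative Cartier map \cite{Kaledin}. What we need in addition is the upper bound on degrees.
It is obtained from Steenrod's external powers.

Section 2 collects the facts about equivariant cohomology that we use. Section 3 contains the Smith
inequality. Gottlieb groups and the sharp bound are treated in Section 4, and arbitrary free actions
in Section 5. Homology and cohomology have coefficients in $\F_p$ unless stated otherwise. A free
action on a finite complex means a finite free $G$-CW complex.

\section{Equivariant cohomology of cyclic groups}

This section contains three preliminary facts. Let $C$ be the cyclic group of order $p$. For a
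$C$-space $W$, we write $W_{hC}=EC\times_CW$ and $H^*_C(W)=H^*(W_{hC})$. Let $v\in H^2(C)$ be a
generator. The ring $H^*(C)$ is a free module of rank two over $\F_p[v]$, and the nonzero elements of
$H^{p-1}(C)$ are not zero divisors.

\subsection{Steenrod powers}
Let $W$ be a space, and let $C$ permute the factors of $W^p$ cyclically. Every class $\xi\in H^i(W)$
has an external power $P(\xi)\in H^{pi}_C(W^p)$, natural in $W$. We denote by $\St(\xi)$ its
restriction to the diagonal. By \cite[Chapter VII]{SE}, this element of $H^*(C)\otimes H^*(W)$ has
the form
\begin{equation}\label{eq:steenrod}
 \St(\xi)=\lambda\, w^i\otimes\xi+\bigl(\text{terms in }H^*(C)\otimes H^{>i}(W)\bigr),
\end{equation}
where $\lambda\in\F_p^*$ and $w$ is a generator of $H^{p-1}(C)$.

\begin{prop}\label{prop:free}
If $\xi_1,\dots,\xi_s\in H^*(W)$ are homogeneous and linearly independent, then
$\St(\xi_1),\dots,\St(\xi_s)$ are linearly independent over $H^*(C)$.
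\end{prop}

\begin{proof}
Suppose that $\sum_\alpha\phi_\alpha\St(\xi_\alpha)=0$ is a nontrivial relation. Let $i$ be the
smallest degree of a class $\xi_\alpha$ with $\phi_\alpha\neq0$. By \eqref{eq:steenrod}, the
component of the relation in $H^*(C)\otimes H^i(W)$ reads
$$
\sum_{\deg\xi_\alpha=i}\lambda_\alpha\,\phi_\alpha w^i\otimes\xi_\alpha=0 .
$$
Since $w$ is not a zero divisor, all $\phi_\alpha$ in this sum vanish, a contradiction.
\end{proof}

\subsection{Two estimates}
The first estimate is the usual upper bound of Smith theory, truncated at a given degree.

\begin{prop}\label{prop:rank}
Let $W$ be a $C$-space. If $H_C^*(W)$ contains $s$ classes of degree at most $D$ which are linearly
independent over $H^*(C)$, then $s\leq b_D(W)$.
\end{prop}

\begin{proof}
We may assume that $b_D(W)$ is finite. Let $A$ be the singular cochain complex of $W$, so that
$H^*_C(W)$ is the hypercohomology $H^*(C;A)$. Let $A'\subset A$ be the canonical truncation in degrees
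$\leq D$. The complex $A/A'$ has no cohomology in degrees $\leq D$, and hence no hypercohomology
there. Thus the given classes lift to $H^*(C;A')$, and this module has rank at least $2s$ over
$\F_p[v]$.

The only simple $\F_p[C]$-module is the trivial one. Therefore, in the derived category, $A'$ is an
iterated extension of $b_D(W)$ shifts of $\F_p$. It follows that the rank of $H^*(C;A')$ over
$\F_p[v]$ is at most $2b_D(W)$.
\end{proof}

The second estimate is the localization theorem with a bound on the denominator. The bound depends
only on the base, and the total space may be of infinite dimension.

\begin{prop}\label{prop:extend}
Let $B$ be a connected $C$-CW complex of finite dimension with nonempty fixed point set $B_0$. Let
$E\to B$ be an equivariant map which is a Serre fibration, and let $E_0$ be the preimage of $B_0$.
If $2a\geq\dim B$, then for every $\eta\in H_C^*(E_0)$ the class $v^a\eta$ is the restriction of a
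class in $H^*_C(E)$.
\end{prop}

\begin{proof}
By the exact sequence of the pair, it suffices to show that $v^a$ annihilates $H^*_C(E,E_0)$.
Consider the Serre spectral sequence of $E_{hC}\to B_{hC}$,
$$
E_2^{s,t}=H^s\bigl(B_{hC},(B_0)_{hC};\mathcal H^t\bigr)\ \Longrightarrow\ H_C^{s+t}(E,E_0),
$$
where $\mathcal H^t$ is the local system formed by the cohomology of the fibers. We have
$E_2^{0,t}=0$, because $B$ is connected and $B_0$ is nonempty. The complex $B$ is obtained from $B_0$
by attaching free orbits of cells of dimension at most $\dim B$. Hence $E_2^{s,t}=0$ for $s>\dim B$.
Thus every class has filtration at least $1$, and a class of filtration greater than $\dim B$ is
zero. Since $v$ is pulled back from the base, multiplication by $v^a$ raises the filtration by $2a$.
\end{proof}

\section{A Smith inequality for free loop spaces}

Let $Y$ be a connected finite complex of dimension at most $N$, and let $LY=\Map(\mathbb R/\Z,Y)$.
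The path components $L_cY$ of $LY$ are labeled by conjugacy classes $c$ of $\pi_1(Y)$. The group $C$
acts by rotating loops through multiples of $1/p$, and it preserves each component. The map
$$
\iota:LY\to LY,\qquad \iota(\gamma)(t)=\gamma(pt),
$$
is equivariant for the trivial action on the source. It sends $L_cY$ to $L_{c^p}Y$.

We replace $Y$ by a homotopy equivalent finite simplicial complex of the same dimension. Then $Y^p$
is a $C$-CW complex of dimension at most $pN$, and its fixed point set is the diagonal.

\begin{prop}\label{prop:theta}
Put $a=\lceil pN/2\rceil$. For every $\xi\in H^i(LY)$ there is a class
$\Theta(\xi)\in H_C^{pi+2a}(LY)$ such that $\iota^*\Theta(\xi)=v^a\St(\xi)$.
\end{prop}

\begin{proof}
The evaluation map
$$
LY\to Y^p,\qquad \gamma\mapsto\bigl(\gamma(0),\gamma(1/p),\dots,\gamma((p-1)/p)\bigr),
$$
is equivariant, and it is a fibration. Let $L'$ be the preimage of the diagonal. A loop
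$\gamma\in L'$ is a concatenation of $p$ loops $\gamma_l(t)=\gamma((l+t)/p)$, where $0\leq l<p$ and
$0\leq t\leq1$. This defines an equivariant map
$$
\rho:L'\to(LY)^p,\qquad \rho(\gamma)=(\gamma_0,\dots,\gamma_{p-1}).
$$
The map $\iota$ takes values in $L'$, and $\rho\circ\iota$ is the diagonal embedding. By Proposition
\ref{prop:extend}, the class $v^a\rho^*P(\xi)$ extends from $L'$ to a class $\Theta(\xi)$ on $LY$.
Then
$$
\iota^*\Theta(\xi)=v^a(\rho\circ\iota)^*P(\xi)=v^a\St(\xi).\qedhere
$$
\end{proof}

\begin{thm}\label{thm:smith}
Let $Y$ be a connected finite complex of dimension at most $N$. For every conjugacy class $c$ of
$\pi_1(Y)$ and every $j\geq0$,
\begin{equation}\label{eq:smith}
 \sum_{c'^p=c}b_j(L_{c'}Y)\leq b_{p(j+N)+1}(L_cY).
\end{equation}
\end{thm}

\begin{proof}
Let $F$ be the union of the components $L_{c'}Y$ with $c'^p=c$. Choose linearly independent
homogeneous classes $\xi_1,\dots,\xi_s\in H^{\leq j}(F)$, and extend them by zero to $LY$. Let
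$\theta_\alpha$ be the restriction of $\Theta(\xi_\alpha)$ to $L_cY$. Its degree is at most
$pj+2a\leq p(j+N)+1$. The pullback of $\theta_\alpha$ under $\iota:F\to L_cY$ equals
$v^a\St(\xi_\alpha)$. By Proposition \ref{prop:free}, the classes $\theta_\alpha$ are linearly
independent over $H^*(C)$. Now Proposition \ref{prop:rank} gives $s\leq b_{p(j+N)+1}(L_cY)$.
\end{proof}

We shall iterate \eqref{eq:smith}. Put $T(j)=p(j+N)+1$. Then
\begin{equation}\label{eq:iterate}
 T^k(j)=p^kj+(pN+1)\,\frac{p^k-1}{p-1}\leq p^k(j+2N+1).
\end{equation}

\section{Gottlieb groups and the rank conjecture}

Here we treat the cases where the components of $LY$ have the same Betti numbers. Let $\tilde Y$ be
the universal cover of $Y$. We say that $Y$ has \emph{loop growth at most $d$} if
$b_j(\Omega\tilde Y)=O(j^d)$. The Poincar\'e series of $\Omega S^n$ is $(1-t^{n-1})^{-1}$ for
$n\geq2$. Hence, a product of spheres, $d$ of which have dimension at least two, has loop growth at
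most $d$.

\begin{prop}\label{prop:count}
Let $Y$ be a connected finite complex of loop growth at most $d$. There are at most $p^d$ conjugacy
classes $c$ of $\pi_1(Y)$ such that $c^p=1$ and $L_cY$ has the same mod $p$ Betti numbers as $L_1Y$.
\end{prop}

\begin{proof}
Put $f(j)=b_j(L_1Y)$, and suppose that there are $s$ such classes. By Theorem \ref{thm:smith},
$sf(j)\leq f(T(j))$. Since $f(0)=1$, equation \eqref{eq:iterate} gives
$$
s^k\leq f\bigl((2N+1)p^k\bigr)
$$
for all $k$. The space $L_1Y$ fibers over $Y$ with fiber $\Omega\tilde Y$. Filtering by skeleta of
$Y$, we get $f(j)\leq\nu\, b_j(\Omega\tilde Y)$, where $\nu$ is the number of cells of $Y$. Thus
$s^k=O(p^{kd})$, and $s\leq p^d$.
\end{proof}

\subsection{The Gottlieb group}
The Gottlieb group $\Got(Y)$ is the image of the evaluation homomorphism
$\pi_1(\Map(Y,Y),\mathrm{id})\to\pi_1(Y)$. It lies in the center of $\pi_1(Y)$ \cite{Gottlieb}.

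\begin{thm}\label{thm:gottlieb}
Let $Y$ be a connected finite complex of loop growth at most $d$. If $\Got(Y)$ contains
$(\Z/p)^r$, then $r\leq d$.
\end{thm}

\begin{proof}
For $g\in\Got(Y)$, the evaluation fibration $L_gY\to Y$ has a section $\sigma$. Since $g$ is central,
its fiber is a single component of $\Omega Y$. The concatenation map
$\gamma\mapsto\sigma(\gamma(0))*\gamma$ from $L_1Y$ to $L_gY$ covers the identity of $Y$, and it is a
homotopy equivalence on fibers. Hence it is a weak equivalence, and Proposition \ref{prop:count}
applies.
\end{proof}

\begin{thm}\label{thm:central}
Let $G=(\Z/p)^r$ act freely on a finite complex $X$ which is homotopy equivalent to a product of $m$
spheres of positive dimensions, or to a compact connected Lie group of rank $m$. Let $G_0\subset G$
be the subgroup of elements which are $G$-equivariantly homotopic to the identity of $X$. Then $G_0$
has rank at most $m$. In particular, $r\leq m$ if $G_0=G$.
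\end{thm}

\begin{proof}
The group $\pi_1(X)$ is finitely generated and abelian. Let $l$ be the rank of its free part. The
space $Y=X/G$ has loop growth at most $m-l$. For spheres, this was noted above. For a Lie group, the
universal cover is homotopy equivalent to a simply connected compact group of rank $m-l$. By Bott's
theorem \cite{Bott}, its loop space has torsion-free integral homology, and the rational homology is
a polynomial algebra on $m-l$ generators.

An equivariant homotopy from the identity to $g\in G_0$ descends to a loop in $\Map(Y,Y)$. The
corresponding element of $\Got(Y)$ is sent to $g$ by the projection $\pi_1(Y)\to G$. Thus the image
of $\Got(Y)$ in $G$ contains $G_0$. Since $\pi_1(X)$ has finite index in $\pi_1(Y)$, we have
$\Got(Y)\cong\Z^{l'}\times E$ with $l'\leq l$ and $E$ finite abelian. By Theorem \ref{thm:gottlieb},
the $p$-rank of $E$ is at most $m-l$. Hence $\dim\Got(Y)\otimes\F_p\leq m$.
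\end{proof}

\begin{rem}
The bound is attained by products of linear actions on odd spheres, and by the $p$-torsion of a
maximal torus. The hypothesis $G_0=G$ holds if the action extends to an action of a torus, but no
torus action is assumed in the theorem.
\end{rem}

\subsection{A homological criterion}
For simply connected products of spheres, the section $\sigma$ can be replaced by a homology class.

\begin{thm}\label{thm:homological}
Let $G=(\Z/p)^r$ act freely on a finite complex $X\simeq S^{n_1}\times\dots\times S^{n_m}$ with all
$n_i\geq2$. Put $Y=X/G$ and $N=\sum n_i$. If the evaluation map $H_N(L_gY)\to H_N(Y)$ is nonzero for
every $g\in G$, then $r\leq m$.
\end{thm}

\begin{proof}
First, we recall Poincar\'e duality for $Y$. The cellular chains of $X$ form a finite free
$\F_p[G]$-complex with top homology $\F_p$ in degree $N$. Hence the transfer
$H_N(Y)\to H_N(X)^G=H_N(X)$ is an isomorphism. Let $[Y]$ be a generator. Cap product with $[Y]$ is an
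isomorphism for coefficients in $\F_p[G]$, by Poincar\'e duality for $X$. A quasi-isomorphism of
finite free complexes is a homotopy equivalence, so the same holds for coefficients in any
$\F_p[G]$-module.

We now work in the derived category of local systems of chain complexes on $Y$, that is, of dg
modules over $C_*(\Omega Y)$. For any object $\mathcal K$, the cap product
\begin{equation}\label{eq:PD}
 [\F_p,\mathcal K]=H^0(Y;\mathcal K)\longrightarrow H_N(Y;\mathcal K)
\end{equation}
is an isomorphism. Indeed, cap product is an isomorphism on the second pages of the spectral
sequences with coefficients in $H_*(\mathcal K)$, and these converge because $Y$ is finite.

Let $\mathcal U_g$ be the local system of chains on the fibers of $L_gY\to Y$. Then
$H_*(Y;\mathcal U_g)=H_*(L_gY)$, and evaluation corresponds to the augmentation
$\mathcal U_g\to\F_p$. By assumption, $[Y]$ lifts to $H_N(Y;\mathcal U_g)$. By naturality of
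\eqref{eq:PD}, the augmentation has a right inverse $\sigma:\F_p\to\mathcal U_g$. Using concatenation
of loops, we obtain a morphism
$$
\mathcal U_1\xrightarrow{\ \sigma\otimes1\ }\mathcal U_g\otimes\mathcal U_1\longrightarrow\mathcal U_g
$$
(this is the loop product of \cite{CS}). The fiber of $L_gY\to Y$ is path connected, so over a point
of $Y$ the morphism $\sigma$ represents the class of a single loop. Concatenation with a loop is a
homotopy equivalence. Therefore $\mathcal U_1\to\mathcal U_g$ is an equivalence, and
$H_*(L_1Y)\cong H_*(L_gY)$. Proposition \ref{prop:count} now gives $p^r\leq p^m$.
\end{proof}

\section{Arbitrary free actions}

In general, the components of $LY$ have different homology. We bound each of them from below in
terms of $Y$, and we bound $L_1Y$ from above in the same terms. The Betti numbers of $Y$ then cancel.

\subsection{Fibrations over a base with $p$-group monodromy}
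For a space $W$, let $P_W(t)$ be its Poincar\'e series and $\bar P_W(t)$ the reduced one.
Inequalities between series are understood coefficientwise. We use the following standard fact: a
finite-dimensional local system over $\F_p$ whose monodromy factors through a finite $p$-group is an
iterated extension of constant systems of rank one.

\begin{prop}\label{prop:ganea}
Let $Y$ be a connected finite complex such that $\pi_1(Y)$ is a finite $p$-group. Let $E\to Y$ be a
fibration with path connected fiber $F$ whose homology is of finite type. Then
$$
P_E(t)\leq P_Y(t)\,P_F(t),\qquad P_Y(t)\leq\frac{P_E(t)}{1-t\bar P_F(t)} .
$$
\end{prop}

\begin{proof}
The first inequality follows from the Serre spectral sequence. For the second one, we use fiberwise
joins, as in Ganea's construction \cite{Ganea}. Put $E_0=\emptyset$. Let $E_{s+1}\to Y$ be the
homotopy pushout of
$$
E_s\longleftarrow E_s\times_YE\longrightarrow E,
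$$
turned into a fibration. The fiber of $E_s\to Y$ is weakly equivalent to the $s$-fold join $F^{*s}$.
Its connectivity tends to infinity, so in each degree $H_*(E_s)\cong H_*(Y)$ for large $s$.

By excision, $H_*(E_{s+1},E_s)$ is the relative homology of the fibration $E_s\times_YE\to E$. The
latter is computed by a Serre spectral sequence over $E$ with coefficients in the relative homology
of $F^{*s}\to\mathrm{pt}$. These coefficients have Poincar\'e series $(t\bar P_F(t))^s$, and they are
pulled back from $Y$. Hence the Poincar\'e series of $(E_{s+1},E_s)$ is at most
$P_E(t)(t\bar P_F(t))^s$. It remains to sum over $s\geq0$.
\end{proof}

\begin{prop}\label{prop:order}
Let $Y$ be a connected finite complex of dimension at most $N$, where $N\geq1$, and let $X$ be its
universal cover. Suppose that $G=\pi_1(Y)$ is abelian of exponent $q=p^k$. Then for every real number
$0<t\leq1$ with $t\bar P_{\Omega X}(t)<1$,
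$$
|G|\leq\frac{t^{-N}}{1-t\bar P_{\Omega X}(t)}\; b_{4qN}(\Omega X).
$$
\end{prop}

\begin{proof}
Let $f_i(j)$ be the sum of $b_j(L_gY)$ over all $g\in G$ with $g^{p^i}=1$. Summing \eqref{eq:smith}
over all $c$ with $c^{p^i}=1$, we obtain $f_{i+1}(j)\leq f_i(T(j))$. By \eqref{eq:iterate},
$T^k(N)\leq q(3N+1)\leq4qN$. Therefore,
\begin{equation}\label{eq:sum}
 \sum_{g\in G}b_N(L_gY)=f_k(N)\leq b_{4qN}(L_1Y).
\end{equation}
Each $L_gY$ fibers over $Y$ with fiber equivalent to $\Omega X$. The first inequality of Proposition
\ref{prop:ganea} gives
$$
b_{4qN}(L_1Y)\leq b_N(Y)\,b_{4qN}(\Omega X).
$$
Truncating the second inequality at degree $N$ and evaluating at $t$, we get
$$
t^N\,b_N(Y)\leq\frac{b_N(L_gY)}{1-t\bar P_{\Omega X}(t)}
$$
for every $g$. Substitute both estimates in \eqref{eq:sum} and divide by $b_N(Y)>0$.
\end{proof}

\subsection{Products of spheres}

\begin{thm}\label{thm:general}
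Let a finite abelian $p$-group $G$ of exponent $q$ act freely on a finite complex
$X\simeq S^{n_1}\times\dots\times S^{n_m}$, where $m\geq1$ and $n=\min n_i\geq2$. Put $N=\sum n_i$ and
$\kappa=N/(m(n-1))$. Then
$$
|G|\leq(80m)^{\kappa m}\,q^m .
$$
In particular, if $G=(\Z/q)^r$ with $q>1$, then $r\leq m(1+\kappa\log_q(80m))$.
\end{thm}

\begin{proof}
We may assume that $q\geq2$. If $N=2$, then $X\simeq S^2$, and $|G|$ divides $\chi(X)=2$. So assume
that $N\geq3$, and put $Y=X/G$.

We claim that $H^i(Y;M)=0$ for $i>N$ and all $\Z[G]$-modules $M$. Indeed, let $i$ be the largest
integer for which the functor $H^i(Y;-)$ is nonzero. This functor is right exact and commutes with
direct sums. Hence $H^i(Y;\Z[G])=H^i(X;\Z)$ is nonzero, and $i\leq N$. Also, $H_i(X;\Z)=0$ for $i>N$.
By Wall's theorem \cite[Theorems E and F]{Wall}, a finite complex with these two properties is
homotopy equivalent to a finite complex of dimension at most $N$. Thus Proposition \ref{prop:order}
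applies with this value of $N$.

We have $P_{\Omega X}(t)=\prod_i(1-t^{n_i-1})^{-1}$. Choose $t=(4m)^{-1/(n-1)}$. Then
$$
P_{\Omega X}(t)\leq\Bigl(1-\frac1{4m}\Bigr)^{-m}\leq\frac43,
\qquad
\frac{t^{-N}}{1-t\bar P_{\Omega X}(t)}\leq\frac32\,(4m)^{\kappa m}.
$$
The number $b_{4qN}(\Omega X)$ counts vectors $(a_1,\dots,a_m)$ of nonnegative integers with
$\sum a_i(n_i-1)\leq4qN$. Such a vector satisfies $\sum a_i\leq4q\kappa m$. Since $\kappa\geq1$ and
$q\geq2$, we obtain
$$
b_{4qN}(\Omega X)\leq\binom{m+\lfloor4q\kappa m\rfloor}{m}\leq\bigl(e(1+4q\kappa)\bigr)^m
\leq(13\kappa q)^m .
$$
Finally, $20\kappa\leq20^\kappa$ for $\kappa\geq1$, and so
$$
|G|\leq\frac32\,(4m)^{\kappa m}(13\kappa q)^m\leq(4m)^{\kappa m}(20\kappa)^mq^m
\leq(80m)^{\kappa m}q^m .\qedhere
$$
\end{proof}

\begin{rem}
For $q=p$, the theorem is inequality \eqref{eq:main}. It also gives the sharp bound $r\leq m$ for all
free actions of $(\Z/q)^r$ when the prime power $q$ exceeds $(80m)^{\kappa m}$, however small the
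prime $p$ may be.
\end{rem}

\begin{rem}
Loop growth alone cannot give the full rank conjecture. The Lie group $G_2$ has rank two and loop
growth at most two, but it contains $(\Z/2)^3$ \cite{BS}. This subgroup acts freely by translations,
each of which is homotopic to the identity. Hence, for Lie groups, the word `equivariantly' cannot be
removed from Theorem \ref{thm:central}. To remove the hypothesis for products of spheres, one would
have to use more about $X$ than the growth of its loop space homology.
\end{rem}

\begin{thebibliography}{99}

\bibitem{AB}
A. Adem, W. Browder, The free rank of symmetry of $(S^n)^k$, Invent. Math. {\bf 92} (1988), 431--440.

\bibitem{AH}
C. Allday, S. Halperin, Lie group actions on spaces of finite rank, Quart. J. Math. Oxford {\bf 29}
(1978), 63--76.

\bibitem{BS}
A. Borel, J.-P. Serre, Sur certains sous-groupes des groupes de Lie compacts, Comment. Math. Helv.
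{\bf 27} (1953), 128--139.

\bibitem{Bott}
R. Bott, An application of the Morse theory to the topology of Lie-groups, Bull. Soc. Math. France
{\bf 84} (1956), 251--281.

\bibitem{Carlsson}
G. Carlsson, On the rank of abelian groups acting freely on $(S^n)^k$, Invent. Math. {\bf 69} (1982),
393--400.

\bibitem{CS}
M. Chas, D. Sullivan, String topology, preprint arXiv:math/9911159.

\bibitem{Conner}
P. E. Conner, On the action of a finite group on $S^n\times S^n$, Ann. of Math. {\bf 66} (1957),
586--588.

\bibitem{Ganea}
T. Ganea, A generalization of the homology and homotopy suspension, Comment. Math. Helv. {\bf 39}
(1965), 295--322.

\bibitem{Gottlieb}
D. H. Gottlieb, A certain subgroup of the fundamental group, Amer. J. Math. {\bf 87} (1965), 840--856.

\bibitem{Hanke}
B. Hanke, The stable free rank of symmetry of products of spheres, Invent. Math. {\bf 178} (2009),
265--298.

\bibitem{Heller}
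A. Heller, A note on spaces with operators, Illinois J. Math. {\bf 3} (1959), 98--100.

\bibitem{Kaledin}
D. Kaledin, Non-commutative Hodge-to-de Rham degeneration via the method of Deligne--Illusie,
Pure Appl. Math. Q. {\bf 4} (2008), 785--875.

\bibitem{OY}
O. B. Okutan, E. Yal\c{c}{\i}n, Free actions on products of spheres at high dimensions,
Algebr. Geom. Topol. {\bf 13} (2013), 2087--2099.

\bibitem{SZ}
E. Shelukhin, J. Zhao, The $\Z/(p)$-equivariant product-isomorphism in fixed point Floer cohomology,
J. Symplectic Geom. {\bf 19} (2021), 1101--1188.

\bibitem{SE}
N. E. Steenrod, D. B. A. Epstein, Cohomology operations, Annals of Mathematics Studies 50,
Princeton University Press, 1962.

\bibitem{V}
K. VandeBogert, Carlsson's conjecture and the generalized total rank conjecture in characteristic two,
preprint arXiv:2607.22844 (2026).

\bibitem{Wall}
C. T. C. Wall, Finiteness conditions for CW-complexes, Ann. of Math. {\bf 81} (1965), 56--69.

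\end{thebibliography}
\end{document}
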